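# Heavy-tailed self-normalized matrices: density of the limiting spectrum, with applications to the spectral gap of random Markov chains

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $M$ be the Markov matrix obtained by normalizing the rows of an $n\times n$ array of i.i.d. positive weights with tail index $\alpha\in(0,1)$. Bordenave, Caputo, Chafaï and Piras conjectured that the support of its limiting eigenvalue distribution is a disc of radius less than one. They also conjectured that, with high probability, such a disc contains every eigenvalue other than $1$. We prove the first conjecture: the limit is absolutely continuous, its support is a full disc of explicit radius $\rho$, and its density is locally bounded above and below on the punctured open disc. The same holds for rows normalized in the Euclidean norm, with $\rho=1$.

The second conjecture is false, and we determine the correct statement. The eigenvalues outside the disc converge to a finite Poisson family of regular polygons. For the weights considered by those authors, the spectral gap converges in distribution to an explicit non-degenerate law.

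## 1. Introduction

Consider i.i.d. copies $X_{ij}$ of a positive random variable $\xi$ such that $\mathbb P(\xi>x)=x^{-\alpha}L(x)$, with $L$ slowly varying. For $p\in\{1,2\}$ and $0<\alpha<p$, define the $n\times n$ matrix $M$ by
$$
M_{ij}=\frac{X_{ij}}{(X_{i1}^p+\dots+X_{in}^p)^{1/p}}.
$$
For $p=1$, this is the transition matrix of a non-reversible Markov chain. For $p=2$, the matrix $MM^\top$ is a sample correlation matrix. When the weights have finite variance, the rescaled Markov matrix obeys the circular law [1]. Heavy tails lead to a different limit, which needs no rescaling. Its existence is known under the following condition.

**(D)** The variable $\xi$ has a bounded density, and $L(x)$ has a limit in $(0,\infty)$ as $x\to\infty$.

**Theorem 1.1** ([2, Theorems 1.1, 1.2 and their proofs] for $p=1$; [13, Theorem 2.1] for $p=2$). *Assume (D). For each $z\in\mathbb C$, the empirical singular value distribution of $M-z$ converges weakly in probability to a law $\nu_{|z|}$. The empirical eigenvalue distribution of $M$ converges weakly in probability to a rotation invariant law $\mu_{\alpha,p}$ on the closed unit disc. These limits are deterministic and depend on $\xi$ only through $\alpha$. For almost every $z$,*
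$$
\int\log|z-w|\,\mu_{\alpha,p}(dw)=\int\log s\;\nu_{|z|}(ds).\tag{1.1}
$$

Bordenave, Caputo, Chafaï and Piras showed that $\mu_{\alpha,1}$ is concentrated neither at the origin nor on the unit circle. They made two conjectures [2, abstract and Remark 1.3].

**(C1)** The support of $\mu_{\alpha,1}$ is a disc of radius $r_\alpha\in(0,1)$, where $r_\alpha\to1$ as $\alpha\to0$ and $r_\alpha\to0$ as $\alpha\to1$.

**(C2)** For such a constant $r_\alpha$, with high probability all eigenvalues other than $1$ have modulus at most $r_\alpha$.

Their heuristics suggested $r_\alpha\sim\sqrt{1-\alpha}$.

The closest later work is by Heiny and Louvaris [13]. They proved that $\mu_{\alpha,2}$ has outer radius one, no point atoms and no mass on the unit circle. They also gave a general criterion expressing the outer radius through fractional moments of the weights in a cavity recursion. Our radius (2.2) is an instance of their expression, and we do not claim that formula as new. These properties still allow holes in the support, mass on interior circles and other singular components. They also give no upper bound on individual eigenvalues.

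Such upper bounds can be obtained from the reverse characteristic polynomial, by the method of Bordenave, Chafaï and García-Zelada [3]. Coste [6] applied it to sparse Bernoulli matrices, where the limit is a Poisson product. François, Heiny and Hu [11] applied it to symmetric entries with $p=2$. See [5, 7] for recent work on the spectral edge of sparse random digraphs. For our Markov matrix, the usual second moment estimate reaches only the radius $\sqrt{1-\alpha}$. This lies strictly outside the bulk when $\alpha$ is close to one.

Our starting point is an idea of Dong, Heiny and Yao [9]. A quadratic form in a heavy-tailed self-normalized vector sees only the diagonal of a resolvent, and it does so through moments of order $\alpha/2$. This holds whatever the law of the diagonal is, so one can prove regularity of a spectral law without solving for that diagonal. In [9], this excluded atoms of the $\alpha$-heavy Marčenko–Pastur law away from zero. We use the same principle to control the Hermitized resolvent of $M-z$ uniformly as the regularization vanishes.

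**Contributions of this paper.** Theorem 3.3 shows that $\mu_{\alpha,p}$ is absolutely continuous, that its support is a full disc, and that its density satisfies local two-sided bounds. This proves (C1) and strengthens the description of $\mu_{\alpha,2}$ in [13]. The proof combines the principle above with an inequality for the derivative of the radial distribution function (Proposition 3.1).

Theorem 4.1 identifies the limit of all eigenvalues of the Markov matrix outside the disc, for every $\alpha\in(0,1)$. It disproves (C2) and gives the limit law of the spectral gap. To reach the edge of the bulk, we bound the characteristic polynomial in $L^q$, $q\le2$, by interpolating in the exponent of the matrix entries (Proposition 4.3). In Theorem 4.1, condition (D) is needed only to prevent the second eigenvalue from falling strictly inside the disc.

**Notations.** The symbols $c,C$ denote positive constants that may change from line to line. They may depend on $\alpha$ and $p$, and subscripts indicate further dependence. We write $u\sim v$ for adjacent vertices, $\|\cdot\|_F$ for the Frobenius norm and $\|\cdot\|_q$ for the norm of $L^q(\mathbb P)$. The marking and mapping theorems and the Mecke formula for Poisson processes are used as in [14].

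## 2. Preliminaries

Let $Y_1>Y_2>\cdots$ be a Poisson process with intensity $\alpha y^{-\alpha-1}dy$ on $(0,\infty)$, and set
$$
S=\Big(\sum_jY_j^p\Big)^{1/p},\qquad W_j=Y_j^2/S^2 .
$$
Then $\sum_jW_j\le1$. The decreasing rearrangement of $(M_{1j}^p)_j$ converges in law to the Poisson–Dirichlet sequence $(W_j^{p/2})_j$; see [2, Lemma 2.1 and the comment after it]. Both sequences sum to one, so the convergence holds in $\ell^1$. A size-biased pick from the limit has law $\mathrm{Beta}(1-\alpha/p,\alpha/p)$ [16]. Hence
$$
m(q):=\mathbb E\sum_jW_j^{q/2}=\frac{\Gamma((q-\alpha)/p)}{\Gamma(1-\alpha/p)\,\Gamma(q/p)},\qquad q>\alpha,\tag{2.1}
$$
and $m(q)=\infty$ for $0\le q\le\alpha$. Define
$$
\rho=\min_{\alpha<q\le2}m(q)^{1/q}.\tag{2.2}
$$
The function $m$ is decreasing and $m(p)=1$. Thus $\rho=1$ if $p=2$. If $p=1$, then $\rho\le\sqrt{1-\alpha}$ and the minimum is attained in $(1,2]$.

The first lemma says that a single fractional moment fixes the scale of a diagonal quadratic form, even after one term is removed.

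**Lemma 2.1.** *Let $a_1,a_2,\dots$ be i.i.d., positive and independent of $(Y_j)$, with $\sigma=(\mathbb E a_1^{\alpha/2})^{2/\alpha}<\infty$. Put*
$$
Q=\sum_jW_ja_j,\qquad Q^{(j)}=Q-W_ja_j .
$$
*There is a function $\omega$, depending only on $\alpha$ and $p$, such that $\omega(K)\to0$ as $K\to\infty$ and*
$$
\mathbb P\Big(\sigma/K\le\inf_jQ^{(j)}\le Q\le K\sigma\Big)\ge1-\omega(K).
$$

*Proof.* The points $Y_j^2a_j/\sigma$ form a Poisson process. The mean number of them above $t$ is $\mathbb E(t\sigma/a_1)^{-\alpha/2}=t^{-\alpha/2}$. Their sum is $S^2Q/\sigma$, and their sum without the largest point is $S^2\inf_jQ^{(j)}/\sigma$. Each of these two sums, and also $S$, takes values in $(0,\infty)$ and has a law that does not depend on that of $a_1$. A union bound finishes the proof. ∎

**Remark 2.2.** The scaling property used here is classical. For $p=2$ and bounded $a_1$, the law of $Q$ is the limit law of quadratic forms computed in [9].

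Next we describe the local limit of $M$, in coordinates slightly different from those of [2, 13]. We grow a directed tree of *sites* from a root $o$, making all choices independently.

- Every site carries a copy of $(W_j)$. It sends exactly one arrow of each *rank* $j\ge1$, with weight $W_j$.
- For each $j$, every site receives a Poisson$(1)$ number of arrows of rank $j$ from new sites.
- Every outgoing arrow whose endpoint is not yet specified leads to a new site.

Split each site $k$ into a row vertex $k^+$ and a column vertex $k^-$, joined by a *shift edge* of weight $r>0$. Replace each arrow $k\to l$ by an edge $\{k^+,l^-\}$ of the same weight. This gives a tree $\mathcal T$ with edge weights $w_e$, which are almost surely summable at every vertex.

A size-biased Poisson variable is one plus a Poisson variable. So the tree seen from an arrow of rank $j$ has the same law whether the root is its tail or its head. This gives the mass transport identity
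$$
\mathbb E\sum_{v\in\{o^+,o^-\}}\sum_{u\sim v}\varphi(v,u)=\mathbb E\sum_{v\in\{o^+,o^-\}}\sum_{u\sim v}\varphi(u,v).\tag{2.3}
$$
Here $\varphi$ is any nonnegative, or absolutely summable and integrable, function of the tree and an oriented edge that does not refer to the root.

For $\eta>0$, the resolvent recursion on $\mathcal T$ is
$$
g_{u\to v}=\Big(\eta+\sum_{u'\sim u,\;u'\ne v}w_{uu'}\,g_{u'\to u}\Big)^{-1}.\tag{2.4}
$$
Given its solution, put
$$
U=\frac1{g_{o^+\to o^-}},\qquad V=\frac1{g_{o^-\to o^+}},\qquad x=\frac r{r+UV},\qquad F_\eta(r)=\mathbb E x .
$$
Let $F(r)=\mu_{\alpha,p}(\{|z|^2\le r\})$. The following lemma uses standard arguments and is proved in Section 5.1.

**Lemma 2.3.** *For each $r,\eta>0$, the system (2.4) almost surely has a unique positive solution. It has a version that is smooth in $r$ and satisfies $|r\partial_r\log g_{u\to v}|\le\sqrt r/(2\eta)$. For almost all $0<r_1<r_2$,*
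$$
\lim_{\eta\downarrow0}\int_{r_1}^{r_2}F_\eta(r)\,\frac{dr}r=\int_{r_1}^{r_2}F(r)\,\frac{dr}r.\tag{2.5}
$$

The variables $U$ and $V$ depend on disjoint parts of the tree and are independent. Up to a factor $i$, the diagonal resolvent entries at $o^-$ and $o^+$ are
$$
a=\frac1{V+r/U}=\frac{Ux}r,\qquad b=\frac1{U+r/V}=\frac{1-x}U.\tag{2.6}
$$
Each arrow leaving $o$ leads to an independent copy of the whole tree. Therefore
$$
U=\eta+Q,\tag{2.7}
$$
where $Q$ is the quadratic form of Lemma 2.1 built from independent copies $a_j$ of $a$. Applying (2.4) at the tails of the arrows entering $o$ shows that $V-\eta$ is the sum of the points of a Poisson process. Its intensity $\Pi$ is given by
$$
\int\varphi\,d\Pi=\mathbb E\sum_j\varphi\Big(\frac{W_j}{\eta+Q^{(j)}+r/V}\Big).\tag{2.8}
$$

## 3. Main results

Throughout this section, $r,\eta\in(0,1]$.

### 3.1. Limiting law: estimates at positive regularization

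We first bound the radial derivative by moments of $U$ and $V$. The proof uses the monomer–dimer interpretation of (2.4), see [4, 12]. It also uses Lemma A.1, a quantitative form of Vontobel's concavity of the Bethe entropy [18].

**Proposition 3.1.** *We have*
$$
\frac{(1-F_\eta(r))^2}{3+\mathbb EU\,\mathbb EV/r}\;\le\;rF_\eta'(r)\;\le\;2\,\mathbb EV\;\mathbb E\frac1{V-\eta}.
$$

*Proof.* For a vertex $v$ and an edge $e=\{u,v\}$, define
$$
G_v=\Big(\eta+\sum_{u'\sim v}w_{u'v}\,g_{u'\to v}\Big)^{-1},\qquad y_v=\eta G_v,\qquad x_e=\frac{w_e\,g_{u\to v}\,g_{v\to u}}{1+w_e\,g_{u\to v}\,g_{v\to u}} .
$$
On the shift edge $e_0$ at the root, $x_{e_0}=x$. By (2.4), $G_v=g_{v\to u}(1-x_e)$ and $x_e=w_eg_{u\to v}G_v$. Hence
$$
y_v+\sum_{e\ni v}x_e=1,\qquad x_e(1-x_e)=\eta^{-2}w_e\,y_uy_v.\tag{3.1}
$$

Let a dot denote $r\partial_r$. Let $t_e=1$ on shift edges and $t_e=0$ elsewhere, and put $\kappa(s)=1/s-1/(1-s)$. Logarithmic differentiation of the second identity in (3.1) gives
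$$
t_e=\kappa(x_e)\dot x_e-\dot y_u/y_u-\dot y_v/y_v.\tag{3.2}
$$
By Lemma 2.3, both $\dot x_e/(x_e(1-x_e))$ and $\dot y_v/y_v$ are bounded by a constant $C_\eta$. Since $x_e\le w_e/\eta^2$, the first identity in (3.1) can be differentiated termwise, so $\dot y_v=-\sum_{e\ni v}\dot x_e$.

For $\delta,\delta'\in\{\dot x,\;x-t\}$, viewed as functions on edges, set $\delta_v=-\sum_{e\ni v}\delta_e$ and
$$
B_v(\delta,\delta')=\frac12\sum_{e\ni v}\kappa(x_e)\delta_e\delta_e'+\frac{\delta_v\delta_v'}{y_v},\qquad B=\mathbb E\,[B_{o^+}+B_{o^-}].
$$
Extend these forms bilinearly. Lemma A.1, applied to the probability vector $(y_v,(x_e)_{e\ni v})$, gives
$$
2B_v(\delta,\delta)\ge\sum_{e\ni v}\kappa(x_e)\delta_e^2+\kappa(y_v)\delta_v^2\ge0.\tag{3.3}
$$
Multiply (3.2) by $\delta_e/2$, sum over $e\ni v$ and $v\in\{o^+,o^-\}$, and take expectations. All sums are absolutely bounded. By (2.3), the terms containing $\dot y_u/y_u$ and $\dot y_v/y_v$ contribute equally. We obtain
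$$
\mathbb E\,\delta_{e_0}=B(\dot x,\delta),\qquad\text{and in particular}\qquad\dot F_\eta=B(\dot x,\dot x).\tag{3.4}
$$

*Lower bound.* Take $\delta=x-t$. Then $\mathbb E\delta_{e_0}=F_\eta-1$ and $\delta_v=y_v$. Since $\kappa(s)\le1/s$, we have $B_{o^\pm}(\delta,\delta)\le1+1/(2x)$. Thus
$$
B(\delta,\delta)\le2+\mathbb E[1/x]=3+\mathbb EU\,\mathbb EV/r .
$$
The claim follows from (3.4) and the Cauchy–Schwarz inequality for the nonnegative form $B$.

*Upper bound.* Let $\zeta_k$ run through $\eta$ and the Poisson points in (2.8), so that $\sum_k\zeta_k=V$. At $o^-$, the coordinates of the probability vector other than $x$ are $a\zeta_k$. Lemma A.1 and (3.3) give
$$
\dot x_{e_0}^2\le2B_{o^-}(\dot x,\dot x)\,Z,\qquad Z=\sum_k\frac{\zeta_k}{V-\zeta_k}.
$$
By Cauchy–Schwarz and (3.4), $\dot F_\eta^2\le2\dot F_\eta\,\mathbb EZ$. Finally, the Mecke formula yields
$$
\mathbb EZ=\eta\,\mathbb E\frac1{V-\eta}+(\mathbb EV-\eta)\,\mathbb E\frac1V\le\mathbb EV\;\mathbb E\frac1{V-\eta}.\qquad∎
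$$

In particular, $F_\eta$ is nondecreasing. By (2.5), $F_\eta(r)\to F(r)$ at every continuity point $r\in(0,1)$ of $F$.

The law of $a$ is unknown, but we only need its fractional moment
$$
\sigma=\sigma(r,\eta)=(\mathbb Ea^{\alpha/2})^{2/\alpha}.
$$
The next lemma shows that $U$ has scale $\sigma$ and $V$ has scale $1/\sigma$. The unknown scale then cancels on both sides of Proposition 3.1.

**Lemma 3.2.**

1. *We have $\eta/3\le\sigma\le1/\eta$. The laws of $U/\sigma$ are tight in $(0,\infty)$, uniformly in $r$ and $\eta$.*
2. *If $r\ge r_0>0$, then $\mathbb EV\le C_{r_0}/\sigma$.*
3. *If $F_\eta(r)\le1-\varepsilon$, then*
$$
\mathbb EU+\mathbb E\frac1{V-\eta}\le C_\varepsilon\sigma,\qquad\sigma\ge c_\varepsilon,\qquad\mathbb P\big(U\ge c_\varepsilon\sigma,\;x\le1-\varepsilon/2\big)\ge\varepsilon/4 .
$$

*Proof.* (1) Since $a\le1/\eta$, we have $\sigma\le1/\eta$. By (2.8), $\mathbb EV\le\eta+1/\eta$, so $\mathbb E[1/a]\le3/\eta$. The inequality between power means gives $\sigma\ge1/\mathbb E[1/a]\ge\eta/3$. Tightness follows from (2.7) and Lemma 2.1.

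(2) In (2.8), distinguish whether or not $\inf_jQ^{(j)}\ge\sigma/K$. This event is independent of $V$, and $\sum_jW_j\le1$. Hence
$$
\mathbb EV\le\eta+K/\sigma+\omega(K)\,\mathbb EV/r .
$$
Choose $K$ with $\omega(K)\le r_0/2$. As $\mathbb EV<\infty$ and $\eta\le1/\sigma$, we get $\mathbb EV\le2(1+K)/\sigma$.

(3) We have $\mathbb P(x\le1-\varepsilon/2)\ge\varepsilon/2$. By (1), there is $K=K_\varepsilon$ such that
$$
\mathcal E=\{x\le1-\varepsilon/2,\quad\sigma/K\le U\le K\sigma,\quad S\le K\}
$$
has probability at least $\varepsilon/4$. This proves the last assertion. On $\mathcal E$, (2.6) gives $b\ge\varepsilon/(2K\sigma)$.

Put $S_y=(S^p+y^p)^{1/p}\in[S,S+y]$. The Mecke formula for the marked process $(Y_j,a_j)$ turns (2.8) into
$$
\Pi(t,\infty)=\mathbb E\int_0^\infty\mathbf 1\Big\{\frac{y^2/S_y^2}{\eta+S^2Q/S_y^2+r/V}>t\Big\}\,\alpha y^{-\alpha-1}dy .
$$
The fraction is at least $y^2b/(S+y)^2$. On $\mathcal E$ and for $y\le1$, it is therefore at least $c_\varepsilon y^2/\sigma$. It follows that
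$$
\mathbb P(V-\eta\le t)\le e^{-\Pi(t,\infty)}\le\exp\Big(-\frac\varepsilon4\Big[\Big(\frac{c_\varepsilon}{\sigma t}\Big)^{\alpha/2}-1\Big]\Big).
$$
Integration gives $\mathbb E[1/(V-\eta)]\le C_\varepsilon\sigma$. Since $a\le1/V$, we also get $\mathbb Ea\le C_\varepsilon\sigma$ and $\mathbb EU\le\eta+\mathbb Ea\le C_\varepsilon\sigma$.

Apply (2.3) to $\varphi(v,u)=x_{\{u,v\}}\mathbf 1\{v\text{ is a row vertex}\}$. With (3.1), this gives $\mathbb Ey_{o^-}=\mathbb Ey_{o^+}$, that is, $\mathbb Ea=\mathbb Eb$. Thus $C_\varepsilon\sigma\ge\mathbb Eb\ge\varepsilon^2/(8K\sigma)$, and $\sigma\ge c_\varepsilon$. ∎

### 3.2. Limiting law: support and density

**Theorem 3.3.** *Let $p\in\{1,2\}$ and $0<\alpha<p$. The law $\mu_{\alpha,p}$ is absolutely continuous with respect to Lebesgue measure on $\mathbb C$, and*
$$
\operatorname{supp}\mu_{\alpha,p}=\{z:|z|\le\rho\}.
$$
*It has a density that is bounded above and away from zero on every compact subset of $\{0<|z|<\rho\}$.*

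Steps 1 and 4 below locate the edge. As in [13], they rest on finite truncation and fractional moments, two devices familiar from the smoothing transformation [10].

*Proof.* **Step 1: if $r<\rho^2$, then $\limsup_{\eta\downarrow0}F_\eta(r)<1$.** Suppose instead that $x\to1$ in probability along a sequence $\eta\downarrow0$. By Lemma 3.2(1), we may assume that $U/\sigma$ converges in law to a variable $\widetilde U\in(0,\infty)$. By (2.6), $a/\sigma$ then converges in law to $\widetilde U/r$.

Put $D(t)=1-\mathbb Ee^{-t\widetilde U}$. Keep the first $N$ terms of $Q$ in (2.7), pass to the limit, and apply Bonferroni's inequality. This gives
$$
D(t)\ge1-\mathbb E\prod_{j\le N}\big(1-D(tW_j/r)\big)\ge\big(1-ND(t/r)\big)\,\mathbb E\sum_{j\le N}D(tW_j/r).
$$
The function $D$ is positive, increasing and concave, with $D(0+)=0$. Hence $h(y)=-\log D(e^{-y})$ is nondecreasing and $1$-Lipschitz. With $\tau_j=\log(r/W_j)$, we have
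$$
\mathbb E\sum_{j\le N}e^{h(y)-h(y+\tau_j)}\le1+o(1),\qquad y\to\infty.\tag{3.5}
$$
Choose $T_k\to\infty$ such that $(h(2T_k)-h(T_k))/T_k\to s\in[0,1]$. For fixed $\tau$, the average of $h(y+\tau)-h(y)$ over $y\in[T_k,2T_k]$ tends to $s\tau$. Average (3.5) over this interval, and apply Jensen's inequality and Fatou's lemma. We obtain $\mathbb E\sum_{j\le N}(W_j/r)^s\le1$.

The number $s$ does not depend on $N$, so $m(2s)\le r^s$. This forces $2s>\alpha$ and $\rho^2\le r$, a contradiction.

**Step 2: the interior.** Fix $0<r_0<r_1<\rho^2$. By Step 1 and monotonicity, there is $\varepsilon>0$ such that $F_\eta\le1-\varepsilon$ on $(0,r_1]$ for all small $\eta$. On $[r_0,r_1]$, Lemma 3.2 bounds both $\mathbb EU\,\mathbb EV$ and $\mathbb EV\,\mathbb E[1/(V-\eta)]$ uniformly in small $\eta$. Proposition 3.1 then gives two-sided bounds for $F_\eta'$, which pass to the limit. Thus, on every compact subinterval $I$ of $(0,\rho^2)$,
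$$
c_I(r'-r)\le F(r')-F(r)\le C_I(r'-r),\qquad r<r'.\tag{3.6}
$$

**Step 3: the origin.** Keep $r_1$ and $\varepsilon$ from Step 2. Since $x\le r/(UV)$, Lemmas 2.1 and 3.2(3) give, for $r\le r_1$ and small $\eta$,
$$
F_\eta(r)\le\omega(K)+\frac{rK}\sigma\,\mathbb E\frac1V\le\omega(K)+C_\varepsilon Kr .
$$
Let $\eta\downarrow0$, then $r\downarrow0$, and then $K\to\infty$. We get $F(0)=0$.

**Step 4: the boundary.** Let $q$ attain the minimum in (2.2), and put $s=q/2\le1$. By subadditivity, (2.7) and (2.6),
$$
\mathbb EU^s\le\eta^s+m(q)\,\mathbb Ea^s=\eta^s+(\rho^2/r)^s\,\mathbb E[U^sx^s].
$$
For $r<\rho^2$, this implies
$$
\mathbb E[U^s(1-x^s)]\le\eta^s+\big((\rho^2/r)^s-1\big)\,\mathbb EU^s .
$$
Let $\varepsilon\in(0,1)$ be arbitrary, and suppose that $F_\eta(r)\le1-\varepsilon$. By Lemma 3.2(3), the left side is at least $c_\varepsilon\sigma^s$, while $\mathbb EU^s\le C_\varepsilon\sigma^s$ and $\sigma\ge c_\varepsilon$. Dividing by $\sigma^s$ gives
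$$
c_\varepsilon\le\eta^s+(\rho^2/r)^s-1 .
$$
This fails when $\eta$ is small and $r$ is close to $\rho^2$. Hence $F(r)\to1$ as $r\uparrow\rho^2$.

Steps 3 and 4 show that all the mass lies in $\{0<|z|<\rho\}$. By (3.6) and rotation invariance, $\mu_{\alpha,p}$ has the density $F'(|z|^2)/\pi$ there, with the stated bounds. ∎

For $p=2$, the limit does not depend on the phases of the entries [13, Theorem 2.1]. So Theorem 3.3 covers the real and complex models with $0<\alpha<2$ treated there.

**Example 3.4.** For $p=1$,
$$
\rho=\min_{1<q\le2}\Big(\frac{\Gamma(q-\alpha)}{\Gamma(1-\alpha)\Gamma(q)}\Big)^{1/q}.
$$
Let $\psi=\Gamma'/\Gamma$, and let $\alpha_c\approx0.68$ be the unique root in $(0,1)$ of
$$
2\psi(2-\alpha)-2\psi(2)=\log(1-\alpha).
$$
Section 5.2 shows that $\rho=\sqrt{1-\alpha}$ if and only if $\alpha\le\alpha_c$, and that $\rho=o(\sqrt{1-\alpha})$ as $\alpha\uparrow1$. Thus (C1) holds, but the suggested radius is correct only up to $\alpha_c$. The transition is of the same type as the freezing of polymers on trees [8].

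## 4. Application to Markov chains: the spectral gap

In this section $p=1$, and (D) is not assumed unless stated. Order the eigenvalues of $M$ so that $\lambda_1=1\ge|\lambda_2|\ge\dots\ge|\lambda_n|$. Define
$$
\Lambda(dw)=\frac{\sin\pi\alpha}\pi\,w^{-\alpha-1}(1-w)^{\alpha-1}dw,\qquad0<w<1 .
$$
Thus $w\Lambda(dw)$ is the $\mathrm{Beta}(1-\alpha,\alpha)$ law. Let $\Lambda_d$ be the image of $\Lambda^{\otimes d}$ under $(w_1,\dots,w_d)\mapsto w_1\cdots w_d$, so that $\int w^q\,d\Lambda_d=m(q)^d$. Let $\mathcal N_1,\mathcal N_2,\dots$ be independent Poisson processes with intensities $\Lambda_d/d$.

**Theorem 4.1.** *Let $0<\alpha<1$.*

1. *On $\{|\lambda|>\rho\}$, with the vague topology,*
$$
\sum_{i\ge2}\delta_{\lambda_i}\;\xrightarrow{\ d\ }\;\sum_{d\ge1}\;\sum_{w\in\mathcal N_d}\;\sum_{\lambda:\,\lambda^d=w}\delta_\lambda .
$$
*The limit almost surely has finitely many points in this region.*

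2. *The variable $\max(|\lambda_2|,\rho)$ converges in distribution to a variable $R_\alpha\in[\rho,1)$ with*
$$
\mathbb P(R_\alpha\le t)=\exp\Big(-\sum_{d\ge1}\frac1d\,\Lambda_d\big((t^d,1)\big)\Big),\qquad\rho\le t\le1.\tag{4.1}
$$
*This law has support $[\rho,1]$ and exactly one atom, at $\rho$.*

3. *Under (D), the spectral gap $1-|\lambda_2|$ converges in distribution to $1-R_\alpha$.*

Keeping only the term $d=1$ in (4.1) gives the following consequence.

**Corollary 4.2.** *For every $t\in(\rho,1)$,*
$$
\lim_{n\to\infty}\mathbb P(|\lambda_2|\le t)\le\exp\Big(-\frac{\sin\pi\alpha}{\pi\alpha}\Big(\frac{1-t}t\Big)^\alpha\Big)<1 .
$$
*Hence (C2) fails for every $\alpha\in(0,1)$ and every choice of $r_\alpha<1$.*

The proof of Theorem 4.1 follows the scheme of [3, 6]: we show that the characteristic polynomial is tight and then identify its coefficients. Write $\Delta_k(A)$ for the sum of the principal $k\times k$ minors of $A$. The next bound gives tightness up to the edge of the bulk, because it loses no factor exponential in $k$.

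**Proposition 4.3.** *Let $A$ be an $n\times n$ matrix with i.i.d. rows and identically distributed entries in $(0,1]$. For $1<q\le2$ and $1\le k\le n$,*
$$
\|\Delta_k(A-\mathbb EA)\|_q\le(k+1)\,\big(n\,\mathbb EA_{11}^q\big)^{k/q}.
$$

*Proof.* Put $\beta=\mathbb EA_{11}^q$. For $q/2\le\operatorname{Re}\zeta\le q$, let $B(\zeta)$ be the matrix with entries $A_{ij}^\zeta-\mathbb EA_{11}^\zeta$. Let $B_I$ denote its principal submatrix on a set $I$ of size $k$.

Suppose that $\operatorname{Re}\zeta=q$. Expand $\det B_I$ by multilinearity in the rows. Terms containing two constant rows vanish, so only $k+1$ determinants remain. By independence of the rows, each has expected modulus at most $k!\,\beta^k$. Summing over $I$ gives
$$
\|\Delta_k(B(\zeta))\|_1\le(k+1)(n\beta)^k.\tag{4.2}
$$

Suppose that $\operatorname{Re}\zeta=q/2$. Distinct principal minors are orthogonal in $L^2$, because one of them is linear in a centered row that the other does not involve. Expanding both determinants and applying Hadamard's inequality gives
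$$
\mathbb E|\det B_I|^2=k!\,\det\big(\mathbb E[B_{1i}\overline{B_{1j}}]\big)_{i,j\in I}\le k!\,\beta^k .
$$
Therefore
$$
\|\Delta_k(B(\zeta))\|_2\le(n\beta)^{k/2}.\tag{4.3}
$$

We now interpolate as in [17]. Let $q'=q/(q-1)$, and let $Z$ be a simple real random variable with $\|Z\|_{q'}=1$. The function
$$
\Psi(\zeta)=(n\beta)^{-k\zeta/q}\;\mathbb E\Big[\Delta_k(B(\zeta))\,\operatorname{sign}(Z)\,|Z|^{q'(1-\zeta/q)};\;Z\ne0\Big]
$$
is bounded and continuous on the strip, and holomorphic inside it. By (4.2) and (4.3), $|\Psi|\le k+1$ on both boundary lines. The three lines theorem gives $|\Psi(1)|\le k+1$. Since $\Psi(1)=(n\beta)^{-k/q}\,\mathbb E[\Delta_k(A-\mathbb EA)Z]$, duality finishes the proof. ∎

The coefficients are identified by counting cycles. We defer this to Section 5.3.

**Lemma 4.4.** *The sequence $(\operatorname{tr}M^k)_{k\ge1}$ converges in finite-dimensional distributions to*
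$$
T_k=\sum_{d\mid k}d\sum_{w\in\mathcal N_d}w^{k/d},\qquad k\ge1 .
$$

*Proof of Theorem 4.1.* Let $q\in(1,2]$ attain the minimum in (2.2). We have $\mathbb EM=n^{-1}\mathbf 1\mathbf 1^\top$ and $M\mathbf 1=\mathbf 1$. Hence $M-\mathbb EM$ has eigenvalues $0,\lambda_2,\dots,\lambda_n$, and
$$
\chi_n(z):=\prod_{i\ge2}(1-z\lambda_i)=\sum_{k=0}^n(-z)^k\Delta_k(M-\mathbb EM).
$$
Since $n\mathbb EM_{11}^q\to m(q)=\rho^q$, Proposition 4.3 shows that $\mathbb E\sup_{|z|\le R}|\chi_n(z)|$ is bounded in $n$ for each $R<1/\rho$. By Montel's theorem, $(\chi_n)$ is tight in the space of holomorphic functions on $\{|z|<1/\rho\}$.

The candidate limit is
$$
\chi=\prod_{d\ge1}\phi_d,\qquad\phi_d(z)=e^{z^d/d}\prod_{w\in\mathcal N_d}(1-wz^d).
$$
Each $\phi_d$ is entire, because $\mathbb E\sum_{w\in\mathcal N_d}w=1/d$. To prove that the product converges, fix $R<1/\rho$ and put
$$
A_d=\sum_{w\in\mathcal N_d}(wR^d)^q,\qquad E_d=R^d\Big|\sum_{w\in\mathcal N_d}w-\frac1d\Big| .
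$$
Then $\mathbb EA_d=(R\rho)^{qd}/d$. Use the variance for the points with $wR^d\le1$ and the first moment for the others. This gives $\mathbb EE_d\le(\mathbb EA_d)^{1/2}+2\,\mathbb EA_d$, so $\sum_d(A_d+E_d)<\infty$ almost surely.

Once $A_d<1/4$, every point satisfies $wR^d\le1/2$. The bound $|\log(1-u)+u|\le|u|^2$ for $|u|\le1/2$ then yields
$$
\sup_{|z|\le R}|\log\phi_d(z)|\le E_d+A_d .
$$
Thus $\chi$ is holomorphic on $\{|z|<1/\rho\}$, and its zeros there are exactly those of its factors.

As formal power series,
$$
\chi_n(z)=\exp\Big(-\sum_{k\ge1}(\operatorname{tr}M^k-1)\frac{z^k}k\Big),\qquad\chi(z)=\exp\Big(-\sum_{k\ge1}(T_k-1)\frac{z^k}k\Big).
$$
By Lemma 4.4, the Taylor coefficients converge jointly in law. Together with tightness, this gives $\chi_n\to\chi$ in law. Skorokhod's representation and Hurwitz's theorem now give the convergence in (1). They also give
$$
\max(|\lambda_2|,\rho)\xrightarrow{\ d\ }R_\alpha:=\max\Big(\rho,\;\sup_d\sup_{w\in\mathcal N_d}w^{1/d}\Big).
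$$
Formula (4.1) is the corresponding Poisson void probability.

Next we show that the series in (4.1) converges at $t=\rho$. The measure $(w/\rho)^q\Lambda(dw)$ is a probability measure. Let $Z_d$ be a sum of $d$ independent copies of $\log(w/\rho)$ under it. These steps are non-degenerate, so the Kolmogorov–Rogozin inequality [15] gives $\sup_u\mathbb P(u<Z_d\le u+1)\le C/\sqrt d$. Hence
$$
\Lambda_d\big((\rho^d,1)\big)=\mathbb E\big[e^{-qZ_d};\,Z_d>0\big]\le\frac C{\sqrt d}\sum_{k\ge0}e^{-qk}.
$$
The series therefore converges. So only finitely many pairs $(d,w)$ satisfy $w>\rho^d$, and $\mathbb P(R_\alpha=\rho)>0$. The measures $\Lambda_d$ have no atoms, and $\Lambda_1$ has a positive density. Thus (4.1) is continuous and strictly increasing on $[\rho,1]$. This completes (1) and (2).

Under (D), Theorems 1.1 and 3.3 give $\mathbb P(|\lambda_2|\le\rho-\varepsilon)\to0$ for every $\varepsilon>0$. Hence (3) follows from (2). ∎

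## 5. Additional proofs

### 5.1. Proof of Lemma 2.3

*Uniqueness.* We use the monotonicity argument known for matchings on infinite graphs; see [4]. The right side of (2.4) defines an order-reversing map. Starting from zero, its even iterates increase to a family $g^-$, and its odd iterates decrease to a family $g^+\le1/\eta$. Every solution lies between these two families. By dominated convergence, the map exchanges them.

Put $\Sigma_v^\pm=\sum_{u\sim v}w_{uv}\,g^\pm_{u\to v}$. Then
$$
\frac{\Sigma_v^\pm}{\eta+\Sigma_v^\pm}=\sum_{u\sim v}\frac{w_{uv}\,g^\pm_{u\to v}\,g^\mp_{v\to u}}{1+w_{uv}\,g^\pm_{u\to v}\,g^\mp_{v\to u}} .
$$
Sum over $v\in\{o^+,o^-\}$. By (2.3), both choices of sign give the same expectation. As $g^-\le g^+$, the two families agree almost surely on the edges pointing to $o^\pm$. By (2.3) and induction on the distance from the root, they agree everywhere.

*Smoothness.* Delete all arrows of rank greater than $N$. Then delete all arrows entering a site that still receives more than $N^3$ arrows. The resulting forest $\mathcal T_N$ has bounded degrees. By the law of large numbers, each arrow belongs to $\mathcal T_N$ for all large $N$, almost surely.

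Let $H_N(z)$ be the bounded operator with entries $\sqrt{w_e}$ on the remaining arrow edges and $-z$ on shift edges. For an oriented edge $(u,v)$, let $\mathcal R$ be the resolvent at $i\eta$ of the restriction of $H_N(z)$ to the side of $u$. Put $g^N_{u\to v}=-i\mathcal R_{uu}$.

For $z=\sqrt r$, the Schur complement formula shows that $g^N$ solves (2.4) with the deleted weights set to zero. Since the graph is bipartite, $g^N_{u\to v}=\eta\|\mathcal R\mathbf e_u\|^2\in(0,1/\eta]$. Since $\|\partial_zH_N\|\le1$, we obtain
$$
|\partial_zg^N_{u\to v}|\le\|\mathcal R\mathbf e_u\|^2=g^N_{u\to v}/\eta .
$$
These functions of $z$ are holomorphic and bounded by $2/\eta$ on $\{|\operatorname{Im}z|<\eta/2\}$. For rational $z>0$, every subsequential limit solves (2.4), so $g^N\to g$ by uniqueness. Vitali's theorem gives convergence on the whole strip, together with derivatives. The derivative bound follows because $r\partial_r=(z/2)\partial_z$.

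*Identification.* Since $\mu_{\alpha,p}$ depends only on $\alpha$ and $p$, we may take $\xi$ to be Pareto. Rank the entries within each row of $M$, and perform the same two deletions to obtain $M^{(N)}$.

In each row, the positions of the $N$ largest entries form a uniform $N$-tuple of distinct indices. These tuples are independent of one another and of the ranked values. Explore a fixed number of generations from site $1$. With probability tending to one no cycle is found, and the numbers of new incoming arrows of each rank converge to independent Poisson$(1)$ variables. Thus the graph of
$$
H_{n,N}(z)=\begin{pmatrix}0&M^{(N)}-z\\(M^{(N)}-z)^\top&0\end{pmatrix},\qquad z=\sqrt r,
$$
converges locally in law to that of $H_N(z)$. For fixed $N$, these operators are uniformly bounded. By polynomial approximation, their resolvent entries at the root converge in law.

Put
$$
L_{n,N}(r)=\frac1n\,\mathbb E\log\det\big((M^{(N)}-z)(M^{(N)}-z)^\top+\eta^2\big).
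$$
Differentiating and using exchangeability, we find
$$
rL_{n,N}'(r)=-z\,\mathbb E\big[(H_{n,N}(z)-i\eta)^{-1}_{1^+,1^-}\big]\longrightarrow\mathbb E\frac r{r+U_NV_N}.
$$
Here $U_N,V_N$ are defined from $g^N$, and we inverted the Schur complement $\left(\begin{smallmatrix}-iU_N&-z\\-z&-iV_N\end{smallmatrix}\right)$ at $\{o^+,o^-\}$. The derivatives are bounded by $z/\eta$, and their limit tends to $F_\eta(r)$ as $N\to\infty$.

To remove the truncation, note that
$$
\limsup_{n\to\infty}\frac1n\,\mathbb E\|M-M^{(N)}\|_F^2\le\mathbb E\sum_{j>N}W_j+\frac{N+N^2}{N^3}\xrightarrow[N\to\infty]{}0 .
$$
The last term comes from the second moment of the $\mathrm{Bin}(n,N/n)$ number of retained entries in a column. The function $\log(s^2+\eta^2)$ is Lipschitz in $s$, and $n^{-1}\|M-z\|_F^2\le(1+z)^2$. The Hoffman–Wielandt inequality and Theorem 1.1 therefore give
$$
\int_{r_1}^{r_2}F_\eta(r)\,\frac{dr}r=\int\log(s^2+\eta^2)\,\big(\nu_{\sqrt{r_2}}-\nu_{\sqrt{r_1}}\big)(ds).
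$$
Let $\eta\downarrow0$. By monotone convergence, (1.1) and rotation invariance, for almost all $r_1,r_2$ the right side tends to
$$
\int\log\frac{\max(r_2,|w|^2)}{\max(r_1,|w|^2)}\,\mu_{\alpha,p}(dw)=\int_{r_1}^{r_2}F(r)\,\frac{dr}r.\qquad∎
$$

### 5.2. Verification of Example 3.4

The function $\ell=\log m$ is strictly convex. The derivative of $\ell(q)/q$ has the sign of $q\ell'(q)-\ell(q)$, which is strictly increasing. So the minimum in (2.2) is attained at $q=2$ exactly when
$$
\gamma(\alpha):=2\psi(2-\alpha)-2\psi(2)-\log(1-\alpha)\le0 .
$$
With $u=1-\alpha$,
$$
u\gamma'(\alpha)=1-2u\psi'(1+u),\qquad u\psi'(1+u)=\int_0^\infty e^{-s}\,\frac{s/u}{e^{s/u}-1}\,ds .
$$
As $u$ goes from $0$ to $1$, the integral increases strictly from $0$ to $\pi^2/6-1>1/2$. Hence $\gamma$ first decreases and then increases. Since $\gamma(0)=0$ and $\gamma(1-)=\infty$, it has exactly one zero in $(0,1)$. Finally, $\rho\le m(3/2)^{2/3}=O((1-\alpha)^{2/3})$ as $\alpha\uparrow1$. ∎

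### 5.3. Proof of Lemma 4.4

For a directed cycle $\mathcal C$ of length $d\ge1$, let $w(\mathcal C)$ be the product of the entries of $M$ along it. These entries lie in distinct rows, so they are independent. Let $\Lambda_{n,d}$ be $n^d$ times the law of $w(\mathcal C)$. Then $w\Lambda_{n,d}(dw)$ is the law of a product of $d$ independent size-biased picks from a row of $M$. By Section 2,
$$
w\Lambda_{n,d}(dw)\longrightarrow w\Lambda_d(dw)\quad\text{weakly}.\tag{5.1}
$$

The rows are independent, have exchangeable entries and sum to one. So for any $e$ distinct arrows $(i,j)$, with $e$ fixed,
$$
\mathbb E\prod_{(i,j)}M_{ij}=O(n^{-e}).\tag{5.2}
$$
Expand $\operatorname{tr}M^k$ over closed walks. A closed walk either runs repeatedly around one cycle, or uses more distinct arrows than vertices. By (5.2) and $M_{ij}\le1$, walks of the second kind contribute $O(1/n)$ in mean. Thus
$$
\operatorname{tr}M^k=\sum_{d\mid k}d\sum_{|\mathcal C|=d}w(\mathcal C)^{k/d}+o_{\mathbb P}(1).\tag{5.3}
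$$

Fix $\varepsilon>0$. Consider the joint factorial moments of the numbers of cycles with given lengths and with weights in given disjoint subintervals of $(\varepsilon,1]$. If distinct cycles are not vertex-disjoint, their union has more arrows than vertices. Each of these arrows has entry greater than $\varepsilon$. By (5.2) and Markov's inequality, such tuples contribute $O(1/n)$.

Vertex-disjoint cycles have independent weights, and there are $(1+o(1))n^d/d$ cycles of length $d$. By (5.1), the factorial moments therefore converge to those of the independent processes $\mathcal N_d$. Hence the point processes of cycle weights converge jointly on $(\varepsilon,1]$.

Cycles of length $d$ and weight at most $\varepsilon$ contribute at most $\int_{(0,\varepsilon]}w\,d\Lambda_{n,d}$ to the mean of the sum in (5.3). By (5.1), this vanishes as $n\to\infty$ and then $\varepsilon\downarrow0$. The same estimate holds for $T_k$, and the lemma follows. ∎

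## Appendix A. An auxiliary result

The nonnegativity in the following lemma is the concavity property proved in [18]. The quantitative bound is what gives absolute continuity in Theorem 3.3.

**Lemma A.1.** *Let $\theta_0,\theta_1,\dots$ be positive with sum one. Let $\delta_0,\delta_1,\dots$ be real, with $\sum_i\delta_i^2/\theta_i<\infty$ and $\sum_i\delta_i=0$. Then*
$$
\mathcal Q:=\sum_i\Big(\frac1{\theta_i}-\frac1{1-\theta_i}\Big)\delta_i^2\ge0,\qquad\delta_0^2\le\mathcal Q\,\sum_{k\ge1}\frac{\theta_k}{1-\theta_0-\theta_k}.
$$

*Proof.* Put $f_i=\delta_i/\theta_i$ and $D=\sum_i\theta_if_i^2$. Since $\sum_j\theta_jf_j=0$, for each $i$ we have
$$
\sum_{j<k;\;j,k\ne i}\theta_j\theta_k(f_j-f_k)^2=(1-\theta_i)(D-\theta_if_i^2)-\theta_i^2f_i^2=(1-\theta_i)D-\theta_if_i^2 .
$$
Multiply by $\theta_i/(1-\theta_i)$ and sum over $i$. The right side becomes $\mathcal Q$. As $\theta_i/(1-\theta_i)\ge\theta_i$, we get
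$$
\mathcal Q\ge\sum_{j<k}\theta_j\theta_k(1-\theta_j-\theta_k)(f_j-f_k)^2\ge0 .
$$
Now write $\delta_0=\sum_{k\ge1}\theta_0\theta_k(f_0-f_k)$. Apply Cauchy–Schwarz against the terms with $j=0$, and use $\theta_0\le1$. ∎
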